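\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}

\let\leq\leqslant
\let\geq\geqslant
\let\wt\widetilde
\let\epsilon\varepsilon
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\bS{\mathbb{S}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\gg{\mathfrak{g}}
\def\gt{\mathfrak{t}}
\def\gm{\mathfrak{m}}
\def\rw{\mathrm{w}}
\def\Mb{\overline{\mathcal{M}}}
\def\git{/\!\!/}
\def\sst{\mathrm{ss}}
\def\tw{\mathrm{tw}}
\def\Fl{\mathrm{Fl}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
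\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{remarks}[equation]{Remarks}
\newtheorem{example}[equation]{Example}

\begin{document}
\title[The abelian/nonabelian correspondence in all genera]{Alternate parts of cohomological field theories and the abelian/nonabelian correspondence in~all~genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define the alternate part of a cohomological field theory with a finite group action. We prove that the Gromov-Witten theory of a smooth projective quotient $X\git G$ is, in every genus, the alternate part of that of the quotient $X\git T$ by a maximal torus. No semisimplicity or positivity is assumed. The description of the quantum cohomology of the Grassmannian as an alternate product, due to Kim and Sabbah, is the genus zero part of a special case.
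\end{abstract}

\maketitle

\section*{Introduction}
Kim and Sabbah \cite{KS} showed that the Frobenius manifold defined by the Grassmannian $G(r,n+1)$ is the $r$-fold alternate product of the one defined by $\PP^n$. This is an instance of the abelian/nonabelian correspondence of \cite{BCK2,CKS}. For a reductive group $G$ acting on a variety $X$, with maximal torus $T$ and Weyl group $W$, the correspondence describes the genus zero Gromov-Witten theory of $Y=X\git G$ as the $W$-anti-invariant part of that of $\wt Y=X\git T$. It was proved for flag manifolds in \cite{CKS}, and for quotients of vector spaces by Webb \cite{Webb} (see \cite[\S1]{CLS}). Versions for flag bundles are in \cite{CLS,CK}. For general $X$, Gonz\'alez and Woodward \cite{GW} give an abelianization formula in terms of the quantum Kirwan map (see also \cite{Gon}).

These results concern rational curves. If the quantum cohomology of $Y$ is semisimple, they determine the higher genus invariants by \cite{Giv1,Tel}; see \cite{BCK1} for the Grassmannian. Otherwise this reconstruction is not available, and the obvious extension of the genus zero formula is already wrong in genus one (Remark \ref{rem:naive}). Coates, Lutz and Shafi \cite[\S1]{CLS} raised the problem of formulating and proving a correspondence in higher genus.

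We solve this problem for all the quotients considered in \cite{BCK2,CKS}. Let $\omega\in H^*(\wt Y)$ be the normalized product of the positive roots. Theorem \ref{th:main} says that, at the generic $W$-invariant point of the quantum cohomology of $\wt Y$,
\begin{itemize}
\item $W$ permutes freely the local factors on which anti-invariant classes live, and $\omega$ is invertible on these factors;
\item the cohomological field theory of $Y$ is obtained by keeping one such factor in each orbit, taking $\omega$ as the new unit, and reassembling these factors with the anti-invariant part of Givental's $R$-matrix.
\end{itemize}
This is an identity of classes on $\Mb_{g,n}$ for all $g$ and $n$. It determines all descendant invariants of $Y$ from those of $\wt Y$. The genus zero correspondence is needed in the proof and is established along the way. We do not treat orbifold quotients.

The proof uses the quotient $Z=(X\times\gg)\git G$, where $\gg$ is the Lie algebra of $G$, with the action of $\CC^*$ by scaling. It is automatically smooth. One of its fixed components is $Y$, and the others are quotients by proper Levi subgroups. We show that each local factor of the equivariant quantum cohomology of $Z$ coming from $Y$ is Galois conjugate to one coming from another component. The theorem then follows by induction on $G$.

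We rely on Givental's localization method \cite{Giv1}, in the form of \cite{CGT}, and on shift operators, in the form of \cite{Ir1}. Our use of shifts is suggested by the reduction conjecture of Iritani and Sanda \cite{Ir2}. The idea of relating fixed components through the equivariant parameter comes from the work of Fan and Lee \cite{FL} and of Iritani and Koto \cite{IK} on projective bundles.

Section \ref{sec:cohft} defines the alternate part. Section \ref{sec:git} states the theorem and works out the Grassmannian. Section \ref{sec:cstar} collects what we need on $\CC^*$-actions, and Section \ref{sec:proof} contains the proof.

\section{Cohomological field theories and their alternate parts}\label{sec:cohft}
In this section $K$ is an algebraically closed field containing $\CC$. Vector spaces are $\ZZ/2$-graded, with the usual sign rule. Operators, units and translation vectors are even.

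\subsection{Givental's operations}
We refer to \cite[\S2]{PPZ}. A cohomological field theory (CohFT) on a finite dimensional space $H$ with a nondegenerate pairing $\eta$ is a family of symmetric maps $\Omega_{g,n}:H^{\otimes n}\to H^*(\Mb_{g,n},K)$ satisfying the gluing axioms. We take $n\geq1$; the case $n=0$ is recovered from the dilaton equation. A \emph{theory} is a CohFT with a flat unit $1$. Then $H$ is a Frobenius algebra with product $\star$. We call its primitive idempotents the \emph{branches} of the theory, and we call the theory \emph{local} if it has only one branch.

An isomorphism $\Psi(z):H[\![z]\!]\to H'[\![z]\!]$ is \emph{symplectic} if $\eta'(\Psi(-z)a,\Psi(z)b)=\eta(a,b)$. Given a CohFT $\Theta$ on $H'$, we let $\Psi^*\Theta$ be the CohFT on $H$ defined by the sum over stable graphs with $\Theta$ at the vertices, $\Psi(-\psi)$ on the legs, and
\[
\frac{\eta'^{-1}-(\Psi(-\psi')\otimes\Psi(-\psi''))\,\eta^{-1}}{\psi'+\psi''}
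\]
on the edges. For $u\in H'[\![z]\!]$, the translated CohFT is
\[
\Theta\langle u\rangle_{g,n}(a_1,\dots,a_n)=\sum_{l\geq0}\frac1{l!}\,\pi_*\Theta_{g,n+l}\big(a_1,\dots,a_n,-\psi u(-\psi),\dots,-\psi u(-\psi)\big),
\]
where $\pi$ forgets the last $l$ points. The sum is finite if $u(0)=0$, and is a formal series in $u(0)$ in general. One has
\begin{equation}\label{eq:rules}
(\Psi'\Psi)^*=\Psi^*\Psi'^*,\qquad\Theta\langle u\rangle\langle u'\rangle=\Theta\langle u+u'\rangle,\qquad(\Psi^*\Theta)\langle u\rangle=\Psi^*(\Theta\langle\Psi u\rangle).
\end{equation}
For a theory $\Theta$ we set $\Theta[v]=\Theta\langle v-1\rangle$. The rule $\Theta\mapsto\Psi^*(\Theta[\Psi1])$, for $\Psi(0)=\id$, is Givental's group action on theories.

\subsection{Splitting along idempotents}
For semisimple theories the next statement is part of Teleman's theorem \cite{Tel}. The second step of the proof adapts the acyclicity of the Ran space \cite[\S3.4]{BD}.

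\begin{proposition}\label{prop:split}
Let $\Omega$ be a theory, and let $1=\sum e$ be a decomposition into orthogonal idempotents. There exist theories $\Theta_e$ on $e\star H$ and a symplectic $\Psi$ with $\Psi(0)=\id$ such that $\Omega=\Psi^*\big((\bigoplus_e\Theta_e)[\Psi1]\big)$.
\end{proposition}

\begin{proof}
\emph{Genus zero.} Let $\star_t$ be the product on the formal Frobenius manifold of $\Omega$. Set $D_a=z\partial_a+a\star_t$, and define $M(t,z)$ by $z\partial_aM=M\circ(a\star_t)$ and $M(0,z)=\id$.

Choose $\xi=\sum c_ee$ with distinct integers $c_e$. The operator $\xi\star_t$ splits $H[\![t]\!]$ into blocks lifting the $e\star H$, and its adjoint action on off-diagonal blocks is invertible. Solving order by order in $z$, we find unique lifts $p_e(t,z)$ of the projectors on these blocks to orthogonal idempotent operators commuting with $D_\xi$. The operator $[D_a,p_e]$ is off-diagonal and commutes with $D_\xi$. Its lowest coefficient in $z$ must then vanish, so it is zero. Hence $Mp_eM^{-1}=p_e(0,z)$. By uniqueness, $p_e(t,-z)$ is the adjoint of $p_e(t,z)$. There is therefore a symplectic $\Psi$ with $\Psi(0)=\id$ and $\Psi p_e(0,z)\Psi^{-1}=e\star{}$.

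Let $\Theta$ be the theory with $\Omega=\Psi^*(\Theta[\Psi1])$. In genus zero, Givental's action is the linear action on Lagrangian cones \cite{Giv2}: we have $\Psi M(t)H[\![z]\!]=M_\Theta(t')H[\![z]\!]$ for a formal change of coordinates $t\mapsto t'$. So $M_\Theta^{-1}(e\star{})M_\Theta$ has no negative power of $z$, and thus equals $e\star{}$. Call a list of insertions \emph{mixed} if it contains elements of two different summands. We have shown that the mixed genus zero correlators of $\Theta$ vanish. As boundary strata span the homology of $\Mb_{0,n}$, the mixed classes $\Theta_{0,n}$ vanish too. In particular,
\begin{equation}\label{eq:tree}
\Theta_{0,2+l}(a,b,e,\dots,e)=\eta(e\star a,b)\in H^0(\Mb_{0,2+l})\qquad(l\geq1).
\end{equation}

\emph{Any genus.} Let $a_1,\dots,a_n\in H$ satisfy $e\star a_1=a_1$ and $e\star a_2=0$. We must show that the component of $\Theta_{g,n}(a_1,\dots,a_n)$ in each $H^j$ is zero. Set $l=j+1$, and let $\gamma\in H^j(\Mb_{g,n+l})$ be the component of $\Theta_{g,n+l}(a_1,\dots,a_n,e,\dots,e)$. Let $p:\cC\to\Mb_{g,n}$ be the universal curve, $\cC^l$ its $l$-th fibre power, and $\varrho:\Mb_{g,n+l}\to\cC^l$ the natural proper surjection.

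Let $f:S\to\Mb_{g,n+l}$ be a map from a smooth connected projective variety. We claim that $f^*\gamma$ depends only on $\varrho f$. After an alteration of $S$, the map $f$ factors through the gluing map of the stratum containing its generic point. By \eqref{eq:tree}, each tree of components that is contracted when the last $l$ points are forgotten only inserts $e$, or multiplies by $e$ at a marking or a node. The remaining pointed components are determined by $\varrho f$. This proves the claim.

By cohomological descent \cite[\S\S8.1--8.2]{Del}, the top weight quotient $\Gr^W_jH^j(\cC^l)$ is the subspace of $H^j(\Mb_{g,n+l})$ on which the two pull-backs to a resolution of $\Mb_{g,n+l}\times_{\cC^l}\Mb_{g,n+l}$ agree. Hence $\gamma=\varrho^*\bar\gamma$ for some $\bar\gamma\in H^j(\cC^l)$.

Let $x_1,x_2$ be the first two sections of $p$. For $J\subset\{1,\dots,l\}$, let $s_J$ be the section of $\cC^l$ with coordinate $x_2$ at the places in $J$ and $x_1$ elsewhere. It lifts to $\Mb_{g,n+l}$ by attaching rational tails. By \eqref{eq:tree}, $s_J^*\bar\gamma=0$ for $J\neq\emptyset$, while $s_\emptyset^*\bar\gamma$ is the class we are interested in. Now $\sum_J(-1)^{|J|}s_J^*$ is induced by the $l$-th tensor power of $x_1^*-x_2^*:Rp_*\QQ\to\QQ$. This morphism factors through $\tau_{\geq1}Rp_*\QQ$, whose $l$-th tensor power has no hypercohomology in degree $j<l$. Hence $s_\emptyset^*\bar\gamma=0$.
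\end{proof}

\subsection{Givental isomorphisms}
We will need translations for which $u(0)$ is not small.

\begin{lemma}\label{lem:rational}
For any theory $\Omega$, the series $\Omega[v]_{g,n}$ is the expansion at $v=1$ of a regular function on the set of $v\in H[\![z]\!]$ with $v(0)$ invertible. Moreover $\Omega[v]_{0,3}(a,b,c)=\eta(a\star b\star c,v(0)^{-1})$.
\end{lemma}

\begin{proof}
The last formula follows from $\int_{\Mb_{0,3+l}}\psi_4\cdots\psi_{3+l}=l!$. For the first assertion, Proposition \ref{prop:split} and \eqref{eq:rules} reduce us to a local theory. The dilaton equation gives $\Omega[cv]_{g,n}=c^{2-2g-n}\Omega[v]_{g,n}$ for scalars $c$. It therefore suffices to show that the series is a polynomial when $v(0)=1-a$ with $a$ nilpotent. By dimension, at most $3g-3+n$ of the extra points carry a term of $v$ of positive order. So it is enough to prove that, for fixed $g,n'$ and large $l$,
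\[
\psi_{n'+1}\cdots\psi_{n'+l}\cdot\Omega_{g,n'+l}(b_1,\dots,b_{n'},a,\dots,a)=0.
\]

By the theorem of Graber and Vakil \cite{GV}, a tautological class of codimension $l$ is a sum of push-forwards from closed strata whose graphs have at least $l-g+1$ vertices of genus zero. In such a graph, the vertices that are not trivalent of genus zero have total valence at most $4(3g-3+n')$. The subgraph of trivalent genus zero vertices thus has a bounded number of connected components, and it carries all but a bounded number of the legs. For large $l$, some component carries at least $\dim H$ insertions $a$. Its contribution factors through their product, which is zero.
\end{proof}

From now on $\Omega[v]$ denotes this function. If $\Omega$ is defined over a $\QQ$-subalgebra of $K$, then $\Omega[v]_{g,n}$ is a polynomial over this subalgebra divided by a power of $\det(v(0)\star{})$. So it commutes with specialization, and it agrees with the series whenever the latter converges adically.

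\begin{definition}
A \emph{Givental isomorphism} between theories $\Omega$ and $\Omega'$ is a symplectic map $\Psi$ such that $\Psi(0)1$ is invertible and $\Omega=\Psi^*(\Omega'[\Psi1])$. A \emph{splitting} of $\Omega$ is a Givental isomorphism from $\Omega$ to a direct sum of local theories.
\end{definition}

For a Givental isomorphism, \eqref{eq:rules} gives $\Omega[v]=\Psi^*(\Omega'[\Psi v])$ as rational functions of $v$. Taking $(g,n)=(0,3)$, we see that $a\mapsto\Psi(0)a\star(\Psi(0)1)^{-1}$ is an isomorphism of algebras. In particular $\Psi$ induces a bijection between branches. It also follows that composites and inverses of Givental isomorphisms are Givental isomorphisms. The dilaton equation shows that $-\id$ is one. Splittings exist by Proposition \ref{prop:split}; we write them $\Psi=(\Psi_e):\Omega\to\bigoplus_e\Theta_e$, with $e$ running over the branches of $\Omega$.

\begin{lemma}\label{lem:block}
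A Givental isomorphism between direct sums of local theories is a direct sum of Givental isomorphisms between the summands.
\end{lemma}

\begin{proof}
Write $\Psi=\sum\Psi_jz^j$ and $\Omega=\Psi^*\Xi$, where $\Xi=\Omega'[\Psi1]$ is still a direct sum. The map $\Psi_0$ is block diagonal once the branches are identified. Suppose that $\Psi_j$ is the first coefficient with a nonzero off-diagonal block, say from $H_1$ to $H'_2$. Take $a\in H_1$ and $b_2,\dots,b_{j+3}\in H_2$, so that $\Omega_{0,j+3}(a,b_2,\dots,b_{j+3})=0$.

Each nonzero term of the graph sum for this class uses an off-diagonal leg or edge, which has complex degree at least $j$. In degree $j$ there is thus exactly one such factor and no other edge. As the vertex carrying $a$ also carries some of the $b_i$, this factor is the leg of $a$. The degree $j$ part is therefore $(-\psi_1)^j$ times the $H^0$-component of $\Xi_{0,j+3}(\Psi_ja,\Psi_0b_2,\dots,\Psi_0b_{j+3})$. This is nonzero for suitable $a$ and $b_i$, a contradiction.
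\end{proof}

\subsection{Theories with a finite group action}
Let $W$ be a finite group with a character $\sgn:W\to\{\pm1\}$, acting on $H$ by automorphisms of a theory $\Omega$. Let $H^a$ be the $\sgn$-isotypic subspace and let $\omega\in H^a$ be even. We denote by $I$ the set of branches $e$ with $e\star H^a\neq0$.

\begin{definition}\label{def:alt}
The pair $(\Omega,\omega)$ is \emph{regular} if $W$ acts freely on $I$ and $e\star\omega$ is invertible in $e\star H$ for all $e\in I$. In this case, choose a splitting $\Psi:\Omega\to\bigoplus\Theta_e$ and representatives $e_1,\dots,e_s$ of $I/W$. Let $\Psi^a$ be the restriction of $|W|^{1/2}(\Psi_{e_1},\dots,\Psi_{e_s})$ to $H^a[\![z]\!]$. The \emph{alternate part} of $(\Omega,\omega)$ is the following CohFT on $H^a$:
\[
\Alt(\Omega,\omega)=(\Psi^a)^*\Big(\big(\Theta_{e_1}\oplus\cdots\oplus\Theta_{e_s}\big)[\Psi^a\omega]\Big).
\]
\end{definition}

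By Lemma \ref{lem:block}, the action of $W$ transported by $\Psi$ permutes the $\Theta_e$ through Givental isomorphisms. Orbits outside $I$ carry no anti-invariant vector, since they carry none modulo $z$. Hence $\Psi^a$ is a symplectic isomorphism. The same lemma, together with the fact that $-\id$ is a Givental isomorphism, shows that $\Alt(\Omega,\omega)$ does not depend on the choices.

There is a criterion for recognizing an alternate part one branch at a time. Let $\Omega'$ be a theory on $H'$, and let $\Phi:H'\to H^a$ be an isometry onto $H^a$ with $\Phi(1)=\omega$. Choose splittings $\Psi$ of $\Omega$ and $\Psi'$ of $\Omega'$. Let $\Phi_{e\epsilon}$ be the blocks of $\Psi\Phi\Psi'^{-1}$, where $e$ and $\epsilon$ are branches of $\Omega$ and $\Omega'$ respectively.

\begin{definition}\label{def:matched}
The branch $\epsilon$ is \emph{matched} if the $e$ with $\Phi_{e\epsilon}\neq0$ form a single free $W$-orbit, and $|W|^{1/2}\Phi_{e\epsilon}$ is a Givental isomorphism for these $e$.
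\end{definition}

It suffices to check the last condition for one $e$ in the orbit. By Lemma \ref{lem:block}, being matched does not depend on the splittings. It is therefore unaffected by extending $K$, and it is preserved by any automorphism of $K$ that fixes $\Omega$, $\Omega'$, $\Phi$ and the action of $W$.

\begin{lemma}\label{lem:criterion}
All the branches of $\Omega'$ are matched if and only if $(\Omega,\omega)$ is regular and $\Phi$ identifies $\Omega'$ with $\Alt(\Omega,\omega)$.
\end{lemma}

\begin{proof}
If $\Phi$ identifies $\Omega'$ with $\Alt(\Omega,\omega)$, then $\Psi^a\Phi$ is a splitting of $\Omega'$, and all branches are matched. Conversely, assume that they are. Different branches give different orbits, because $\Phi$ is an isometry and the $\Phi_{e\epsilon}$ are isomorphisms. The union of these orbits is $I$, and $e\star\omega$ is invertible for $e\in I$ because Givental isomorphisms preserve invertibility. So $(\Omega,\omega)$ is regular and $\Psi^a\Phi$ is a Givental isomorphism, which is the assertion.
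\end{proof}

\section{Application to GIT quotients}\label{sec:git}

\subsection{Setting}\label{subsec:setting}
Let $G$ be a connected reductive complex group, with maximal torus $T$, Weyl group $W$ and positive roots $R_+$. Set $2\rho=\sum_{\alpha\in R_+}\alpha$.

\begin{assumption}\label{ass}
$X$ is a smooth connected $G$-variety, projective over an affine variety, with $H^0(X,\cO)^T=\CC$. It carries an ample $G$-linearized line bundle $\cL$ such that $T$ acts freely on the semistable locus $X^\sst(T)$.
\end{assumption}

This covers the projective varieties of \cite{BCK2,CKS}, without their condition on the codimension of the unstable locus. It also covers linear quotients, and Grassmann bundles over an arbitrary smooth projective base. The stabilizer of a point of $X^\sst(G)$ contains no nontrivial semisimple element, and closed orbits have reductive stabilizers. So $G$ acts freely on $X^\sst(G)$, and $Y=X\git G$ and $\wt Y=X\git T$ are smooth and projective.

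We identify a character of $T$ with the first Chern class of the associated line bundle on $\wt Y$, and we set
\[
\omega=\sqrt{(-1)^{|R_+|}/|W|}\ \prod_{\alpha\in R_+}\alpha.
\]
The maps $\kappa:H^*_G(X)\to H^*(Y)$ and $\wt\kappa:H^*_T(X)\to H^*(\wt Y)$ are onto \cite{Kir}, and $\int_Y\kappa(a)=\int_{\wt Y}\omega^2\,\wt\kappa(a)$ by Martin's formula \cite{Mar}. Hence there is an isometry onto the anti-invariant part
\[
\Phi:H^*(Y)\longrightarrow H^*(\wt Y)^a,\qquad\Phi(\kappa(a))=\omega\,\wt\kappa(a).
\]

Let $k\supset\CC$ be an algebraically closed coefficient field. Choose finitely many $G$-linearized line bundles $\cL_j$ and elements $x_j\in k^*$. A curve of class $d$ is counted with the \emph{weight}
\begin{equation}\label{eq:weight}
q^d=Q^{\cL\cdot d}\prod_jx_j^{\cL_j\cdot d}\ \text{ on }Y,\qquad\wt q^{\,d}=(-1)^{2\rho\cdot d}q^d\ \text{ on }\wt Y.
\end{equation}
Taking the $x_j$ algebraically independent gives the usual Novikov variables. We denote by $\Omega^Y_\sigma$ the Gromov-Witten theory of $Y$ at the point $\sigma$, with any number of extra insertions $\sigma$. Its fundamental solution $M_Y(\sigma)=M_Y(\sigma,z)$ is
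\[
(M_Y(\sigma)a,b)=(a,b)+\sum_{d,l}\frac{q^d}{l!}\Big\langle a,\sigma,\dots,\sigma,\frac b{z-\psi}\Big\rangle_{0,l+2,d}.
\]
It is symplectic, it satisfies $M_Y(\sigma)1=1+\sigma/z+O(z^{-2})$, and it reduces to $e^{\sigma/z}$ modulo $Q$. We use the same notation for other varieties.

Let $t$ be the general even element of $H^*(\wt Y)^W$. Write $t^{\leq2}$ and $t^{\geq4}$ for its coordinates in cohomological degrees $\leq2$ and $\geq4$. By the dimension axiom, $\Omega^{\wt Y}_t$ is defined over
\[
\cA=k[t^{\geq4}][\![Q,t^{\leq2}]\!],
\]
and it is $W$-invariant. The \emph{mirror map} $\sigma_Y(t)\in H^*(Y)\otimes\cA$ is defined by
\[
M_{\wt Y}(t)\,\omega=\omega+z^{-1}\Phi(\sigma_Y(t))+O(z^{-2}).
\]
Modulo $Q$ it is the linear map $t\mapsto\Phi^{-1}(\omega t)$, which is onto the even part of $H^*(Y)$.

\subsection{The correspondence}

\begin{theorem}\label{th:main}
Under Assumption \ref{ass}, the following holds.
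\begin{enumerate}
\item[(a)] $M_{\wt Y}(t)\,\Phi=\Phi\,M_Y(\sigma_Y(t))$.
\item[(b)] Over an algebraic closure of $\Frac\cA$, the pair $(\Omega^{\wt Y}_t,\omega)$ is regular, and for all $g,n$ and all $a_1,\dots,a_n\in H^*(Y)$ we have, in $H^*(\Mb_{g,n})$,
\[
(\Omega^Y_{\sigma_Y(t)})_{g,n}(a_1,\dots,a_n)=\Alt(\Omega^{\wt Y}_t,\omega)_{g,n}(\Phi a_1,\dots,\Phi a_n).
\]
\end{enumerate}
\end{theorem}

Statement (a) is the genus zero correspondence of \cite{CKS}, written in terms of fundamental solutions. Statement (b) is the purpose of this article. Both are proved in Section \ref{sec:proof}.

\begin{remarks}\mbox{}
\begin{enumerate}
\item The mirror map has a formal section, so (b) determines the Gromov-Witten classes of $Y$ in every genus and degree. With (a) and the comparison of ancestors and descendants \cite{KM}, it expresses the descendant invariants of $Y$ in terms of those of $\wt Y$. The splitting needed to evaluate the right-hand side is computed from genus zero data, as in the proof of Proposition \ref{prop:split}.
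\item The $H^0$-component of the right-hand side of (b) is $|W|^{-g}$ times the $H^0$-component of $(\Omega^{\wt Y}_t)_{g,1}(\Phi a_1\star\cdots\star\Phi a_n\star\omega^{2-2g-n})$, where $\omega$ is inverted on the branches in $I$. This is a formula of Vafa-Intriligator type for an arbitrary quotient.
\end{enumerate}
\end{remarks}

\begin{remark}\label{rem:naive}
In \cite{BCK2} the genus zero invariants of $Y$ are compared with $1/|W|$ times those of $\wt Y$, twisted by the Euler class of the sum of the root line bundles. This formula does not extend to genus one. In degree zero, the integral of $\psi_1$ is $\chi(Y)/24$ for $Y$, and $\chi(\wt Y)/24$ for the twisted theory. For $G(r,n+1)$ with $r\geq2$, the formula would give $\binom{n+1}r=(n+1)^r/r!$.
\end{remark}

\begin{corollary}\label{cor:special}
The formula in (b) also holds after any specialization of $\cA$ to an algebraically closed field at which $(\Omega^{\wt Y}_t,\omega)$ is regular.
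\end{corollary}

\begin{proof}
Let $\cO$ be the strict henselization of $\cA$ at the given point. It is a normal domain containing $\cA$, and the branches at the point lift to idempotents over $\cO$. For these idempotents, the map $\Psi$ of Proposition \ref{prop:split} is constructed over $\cO$, and hence so are the $\Theta_e$. The formula of Definition \ref{def:alt}, written with these idempotents, is then defined over $\cO$ and specializes to the alternate part at the point. It also computes the generic alternate part, as one sees by splitting each $\Theta_e$ further.
\end{proof}

\begin{example}[The Grassmannian]
Let $X=\Hom(\CC^r,\CC^{n+1})$ and $G=GL_r$, with $r\leq n$. Then $Y=G(r,n+1)$ and $\wt Y=(\PP^n)^r$. By the product formula \cite{Beh}, $\Omega^{\wt Y}_0=(\Omega_0^{\PP^n})^{\otimes r}$, where $\PP^n$ has Novikov variable $(-1)^{r-1}Q$. The branches are the $r$-tuples $(y_1,\dots,y_r)$ of roots of $y^{n+1}=(-1)^{r-1}Q$, and $I$ consists of the tuples with distinct entries. On these, $\omega$ is a nonzero multiple of $\prod_{i<j}(y_i-y_j)$. So the point $t=0$ is regular, and $\sigma_Y(0)=0$ for degree reasons. In all genera we obtain
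\[
\Omega_0^{G(r,n+1)}\simeq\Alt\big((\Omega_0^{\PP^n})^{\otimes r},\omega\big)\quad\text{on }\wedge^rH^*(\PP^n).
\]
The sign of $Q$ and the constant in $\omega$ are the translation by $(r-1)i\pi$ and the factor $\rho_r$ of \cite[\S2.3]{KS}. Since this example is semisimple, it can also be deduced from \cite{KS} and \cite{Tel}. Such an argument does not apply to a general $X$.
\end{example}

\section{Varieties with an action of $\CC^*$}\label{sec:cstar}
In this section $Z$ is a smooth connected variety, projective over an affine variety, with an action of $\CC^*$ that contracts the affine variety to a point as $s\to0$. The fixed components $i_F:F\hookrightarrow Z$ are projective. The equivariant cohomology $H_Z=H^*_{\CC^*}(Z,k)$ is free over $H^*_{\CC^*}(\mathrm{pt},k)=k[m]$. Integrals are defined by localization. The fundamental solution $M_Z$ preserves $H_Z$ when expanded in $z^{-1}$, since evaluation maps are proper (see \cite[\S2]{Ir1}). Its coefficients are rational in $(m,z)$, with products of linear forms over $\QQ$ as denominators.

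We fix a weight $q^d$ as in \eqref{eq:weight}, defined by equivariant line bundles. Let $\tau^i$ be finitely many variables, let $k'$ be an algebraic closure of $k(m)$, and set
\[
\cB=k[m][\![Q,\tau^i]\!],\qquad\cB'=k'[\![Q,\tau^i]\!],\qquad\gm=(Q,\tau^i).
\]
We fix an even point $\theta\in H_Z\otimes_{k[m]}\gm\cB$ and write $M_Z=M_Z(\theta)$. The equivariant Chern roots of the normal bundle $N_F$ are written $u=wm+y$, with $w\in\ZZ\smallsetminus\{0\}$ and $y$ nilpotent. Euler classes are denoted by $\eu$.

\subsection{Localization}
Define $\Gamma_F=e^{\gamma_F/z}\,\Gamma_F^+$ by
\[
\gamma_F=-\sum_u\Big(u\log\frac u{wm}-y\Big),\qquad\Gamma_F^+=\prod_uu^{-1/2}\exp\Big(-\sum_{j\geq1}\frac{B_{2j}}{2j(2j-1)}\frac{z^{2j-1}}{u^{2j-1}}\Big),
\]
where the $B_{2j}$ are the Bernoulli numbers. Note that $\gamma_F\in m^{-1}H^{\geq4}(F)[m^{-1}]$. We give $F$ the weight $q^d\prod_u(wm)^{-y\cdot d}$, with coefficient field $k'$. Below, $M_Z$ is expanded at $z=0$.

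\begin{proposition}\label{prop:loc}
There are unique points $t_F\in H^*(F)\otimes\cB'$, and unique operators $\Psi_F$ over $\cB'[\![z]\!]$, such that
\[
\Gamma_F\,i_F^*M_Z=M_F(t_F)\,\Psi_F.
\]
Modulo $Q$ we have $t_F=i_F^*\theta+\gamma_F$ and $\Psi_F=\Gamma_F^+i_F^*$. The map $\Psi=(\Psi_F)$ is a Givental isomorphism from $\Omega^Z_\theta$ to $\bigoplus_F\Omega^F_{t_F}$.
\end{proposition}

\begin{proof}
Uniqueness is that of the Birkhoff factorization, and the formulas modulo $Q$ follow from it. For existence we follow \cite{Giv1} and \cite[\S3]{CGT}; see \cite[Appendix A]{Jan} for the formulation on $\Mb_{g,n}$. Let $\Omega^\tw$ and $M^\tw$ refer to the theory of the whole fixed locus twisted by $\eu(N_F)^{-1}$, and let $i^*=(i_F^*)$.

A component of a fixed stable map either maps to the fixed locus, or is a rational cover of an orbit closure with at most two special points. Consider the maximal connected subcurves mapping to the fixed locus that survive stabilization with respect to the $n$ distinguished markings. The rest of the curve is a union of trees. Each tree is attached to these subcurves at one or two nodes, where its tangent line has nonzero weight. Such nodes cannot be smoothed equivariantly, whether or not the orbits are isolated. The virtual localization formula \cite{GP} factors along them, each contributing $1/(-\psi_{\mathrm{tree}}-\psi)$.

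Summing over trees gives three series:
\begin{itemize}
\item $P(\psi)$, the sum of $i^*\theta$ and of the trees with one node and no distinguished marking;
\item $A(\psi)$, the sum of $i^*$ and of the trees with one node and one distinguished marking;
\item $V(\psi',\psi'')$, the sum of the trees with two nodes.
\end{itemize}
Thus $\Omega^Z_\theta$ is a sum over stable graphs, with $A$ on the legs and $V$ on the edges. The vertices carry the twisted descendant classes with any number of insertions $P(\psi)$.

Let $[\ ]_+$ denote the regular part at $z=0$. As $P\equiv0\bmod\gm$, there is a unique $s\equiv0\bmod\gm$ such that $P^+(z)=[M^\tw(s,z)^{-1}(P(-z)-s)]_+$ vanishes at $z=0$. Set $A^+(z)=[M^\tw(s,z)^{-1}A(-z)]_+$, and define $V^+(z,z')$ in the same way in both variables. The comparison of descendants with ancestors (\cite{KM}, \cite[Appendix 2]{CG}) turns the graph sum into one with vertices $\Omega^\tw_s\langle P^+/z\rangle$, legs $A^+(-\psi)$ and edges $V^+(-\psi',-\psi'')$.

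Now apply the same decomposition to the genus zero series $M_Z$, $zM_Z1$ and $(M_Z(z)\otimes M_Z(z'))\eta^{-1}/(z+z')$, the last being the two-point descendant function. Each marking carrying descendants lies either on a cover of an orbit or on a subcurve mapping to the fixed locus. Summing over these cases gives
\begin{gather*}
i^*M_Z=M^\tw(s)A^+,\qquad z\,i^*M_Z1=M^\tw(s)(z+P^+),\\
\frac{(i^*M_Z\otimes i^*M_Z)\,\eta^{-1}}{z+z'}=\big(M^\tw(s)\otimes M^\tw(s)\big)\Big(\frac{\eta_\tw^{-1}}{z+z'}+V^+\Big).
\end{gather*}
Hence $A^+$ is symplectic, $V^+$ is the edge term attached to $A^+$, and $P^+/z=A^+1-1$. So $A^+$ is a Givental isomorphism from $\Omega^Z_\theta$ to $\Omega^\tw_s$.

Finally, the quantum Riemann-Roch theorem \cite{CG}, in ancestor form, says that $(\bigoplus\Gamma_F)M^\tw(s)=(\bigoplus M_F(t_F))R$ for a Givental isomorphism $R$ from $\Omega^\tw_s$ to $\bigoplus\Omega^F_{t_F}$. Here the divisor equation has been used to absorb the factors $(wm)^{-y/z}$ into the weight. The theorem is stated in \cite{CG} for numerical invariants. Its two ingredients, Grothendieck-Riemann-Roch on the universal curve and the comparison with ancestors, are identities of cycles on the spaces of stable maps, so it holds after push-forward to $\Mb_{g,n}$. By homogeneity, the coefficients are Laurent polynomials in $m^{1/2}$. We take $\Psi=RA^+$.
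\end{proof}

We say that a branch of $\Omega^Z_\theta$ \emph{belongs to} $F$ if $\Psi$ sends it to a branch of $\Omega^F_{t_F}$. The sum $\epsilon_F$ of these branches is defined over $\cB'$. Modulo $\gm$, it is the class equal to $1$ on $F$ and to $0$ on the other components.

\subsection{Shift operators}
For $h\in\QQ$ we set
\[
\Delta(u,h,z)=\frac{\prod_{b\leq0}(u+bz)}{\prod_{b\leq h}(u+bz)},\qquad b\text{ running over }h+\ZZ.
\]
Let $\ell_F$ and $\ell_{j,F}$ be the $\CC^*$-weights of $\cL$ and $\cL_j$ on $F$, and choose compatible roots of the $x_j$. For $c\in\QQ$, we define an operator $\cS_c$ on localized classes by
\[
i_F^*(\cS_cf)=Q^{c\ell_F}\prod_jx_j^{c\ell_{j,F}}\prod_u\Delta(u,cw,z)\cdot(i_F^*f)(m+cz,z).
\]
For integral $c$ these are the operators of \cite[Def.~3.13]{Ir1}, up to normalization. The following assertions are understood coefficientwise in $Q$ and the $\tau^i$.

\begin{lemma}\label{lem:shift}\mbox{}
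\begin{enumerate}
\item[(i)] Let $c\neq0$ have denominator $\nu$, and let $\mu\subset\CC^*$ be the subgroup of order $\nu$. For $a\in H_Z$, the expansion of $\cS_c(M_Za)$ at $z=\infty$ is the restriction to the fixed locus of an element of $H^*_{\CC^*}(Z^\mu)(\!(z^{-1})\!)$. If $c<0$, this element comes from compactly supported cohomology.
\item[(ii)] Let $\bS_\pm=M_Z^{-1}\cS_{\pm1}M_Z$. Assume that $Z$ has a proper equivariant map to a vector space with positive weights $d_1,\dots,d_r$. Then $\bS_-$ and $\prod_i\prod_{b=1}^{d_i}(d_im+bz)\,\bS_+$ preserve $H_Z[z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the smooth Deligne-Mumford stack
\[
E=\big[(Z\times(\CC^2\smallsetminus0))/\CC^*\big],\qquad s(x,v_1,v_2)=(s^{c\nu}x,sv_1,s^\nu v_2).
\]
It is a bundle over $\PP(1,\nu)$, with fibre $Z$ over $0=\{v_2=0\}$ and $[Z/\mu]$ over $\infty=\{v_1=0\}$. Let the given $\CC^*$ act on $Z$, and let a second $\CC^*$, the rotation, act on $v_1$ with weight $-z/\nu$. The equivariant parameter of $Z$ is then $m$ over $\infty$ and $m+cz$ over $0$. The tangent weight at $0$ is $z$.

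(i) Take the moduli space of genus zero twisted stable maps to $E$ \cite{AGV} whose degree is that of a section, with $l+1$ ordinary markings and one last marking. In the locus fixed by the rotation, let $\cM$ be the open and closed part where the last marking is the point $\infty$ of the horizontal component, and everything else lies over $0$. The last marking gives an evaluation map $\ev:\cM\to Z^\mu$, up to the trivially acting group $\mu$.

The map $\ev$ is proper. Indeed, the moduli space is proper over the space of sections of the bundle obtained by replacing $Z$ with its affinization, and the rotation invariant sections of that bundle embed as a closed subscheme of its fibre over $\infty$. If $c<0$, an invariant section through $x\in Z^\mu$ extends over $0$ only if $\lim_{s\to\infty}sx$ exists. Then $x$ lies in the compact fibre of the affinization map, so $\cM$ is proper.

Insert $za$ at the first marking and $\theta$ at the next $l$, divide by $l!$ and by the Euler class of the virtual normal bundle of $\cM$, and push forward by $\ev$. Summing over $l$ and over the degrees gives an element of $H^*_{\CC^*}(Z^\mu)(\!(z^{-1})\!)$, with compact support if $c<0$. We compute its restriction to $F$ by further localization.

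The horizontal component is now the constant section through a point of $F$, on which $\cL$ has degree $c\ell_F$, and likewise for the $\cL_j$. A normal line with Chern root $u$ gives the line bundle $\cO(c\nu w)$ on $\PP(1,\nu)$. Its $H^0$ and $H^1$ have weights $u+bz$, with $b\in cw+\ZZ$ and with $0\leq b\leq cw$ and $cw<b<0$ respectively. The factors with $b=0$ are cancelled by $\eu(N_{F/Z^\mu})$, which leaves $\prod_u\Delta(u,cw,z)$. The curves over $0$, with their node factor $1/(z-\psi)$, contribute $(i_F^*M_Za)(m+cz,z)$. We get $i_F^*\cS_c(M_Za)$, up to a nonzero constant and a power of $z$ that do not depend on $F$.

(ii) For $c=\pm1$, \cite[Th.~3.14]{Ir1} identifies $\bS_\pm$ with the operator defined by the virtual counts of sections of $E$, with one marking over $0$ and the output marking over $\infty$. It is stated for $c=-1$, but its proof by localization applies to both signs. The moduli spaces are proper over $\bigoplus_iH^0(\PP^1,\cO(cd_i))$. For $c=-1$ this space is zero, so the push-forward needs no localization. For $c=1$, it is the direct sum of its fibre at $\infty$ and the space $V$ of sections vanishing at $\infty$. The map to $Z\times V$ given by the output evaluation and the projection to $V$ is proper. Hence the push-forward to $Z$ needs no localization after multiplication by $\eu(V)=\prod_i\prod_{b=1}^{d_i}(d_im+bz)$.
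\end{proof}

\subsection{Conjugate branches}

\begin{proposition}\label{prop:conj}
Assume that $Z$ has a proper equivariant map to a vector space with positive weights $d_1,\dots,d_r$, and that the $\partial\theta/\partial\tau^i$ span the even part of $H_Z$. Let $Y$ be a fixed component all of whose normal weights are $1$, of codimension $N>D:=\sum d_i$. Then each branch of $\Omega^Z_\theta$ is conjugate over $\Frac\cB$ to a branch that does not belong to $Y$.
\end{proposition}

\begin{proof}
Twist the linearizations so that $\ell_Y=\ell_{j,Y}=0$. As $Y$ is the source of the Bia\l ynicki-Birula decomposition, $\ell_F<0$ for $F\neq Y$. By Lemma \ref{lem:shift}(ii) we can set $S_\pm=\bS_\pm|_{z=0}$. These operators are linear over $\cB$, and they are inverse to each other because $\cS_1\cS_{-1}=\id$. The operators $S_-$ and $Q^am^DS_+$ are defined over $\cB$ for large $a$. Since $\bS_\pm$ commutes with $z\partial_i+(\partial_i\theta)\star{}$, the operator $S_\pm$ commutes with multiplication by even classes. Modulo $\gm$, the operator $S_-$ acts on the summand $\epsilon_Y\star H_Z$ as the cup product with $\eu(N_Y)$, whose only eigenvalue is $m^N$.

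Suppose that a whole conjugacy class of branches belongs to $Y$. Its sum $\epsilon$ is defined over $\Frac\cB$. Let $n>0$ be the rank of $\epsilon\star H_Z$. The characteristic polynomial of $m^{-N}S_-$ on $\epsilon\star H_Z$ is a monic factor of that on $\epsilon_Y\star H_Z$. As $\cB'$ is normal, it has coefficients in $\cB'$, and modulo $\gm$ all its roots equal $1$. Therefore
\[
\det\big(Q^am^DS_+\,|\,\epsilon\star H_Z\big)\in Q^{an}m^{n(D-N)}(1+\gm\cB').
\]
This determinant lies in $\Frac\cB$ and is integral over $\cB$, so it lies in $\cB=k[m][\![Q,\tau^i]\!]$. This is impossible, since $D<N$.
\end{proof}

\section{The adjoint representation and the proof of the theorem}\label{sec:proof}
We argue by induction on the number of roots, for all $X$, all coefficient fields and all weights. There is nothing to prove if $G=T$, or if $Y$ is empty, since then $H^*(\wt Y)^a=0$. We exclude these cases.

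\subsection{The varieties $Z$ and $\wt Z$}
Let $X'=X\times\gg$, with the pull-back of $\cL$, and let $\CC^*$ act by scaling on $\gg$. Set $Z=X'\git G$ and $\wt Z=X'\git T$. For a cocharacter $\lambda$ of $T$, let $G_\lambda$ be its centralizer, with Weyl group $W_\lambda$. Let $X'_\lambda\subset X'$ be the smooth closed subvariety on which $\CC^*$ acts through $\lambda$.

\begin{lemma}\label{lem:Z}\mbox{}
\begin{enumerate}
\item[(i)] $T$ acts freely on $X'^{\,\sst}(T)$. Hence $Z$ and $\wt Z$ are smooth, and they satisfy the assumptions of Section \ref{sec:cstar}.
\item[(ii)] The map $Z\to\gg\git G$ is proper. Its target is a vector space of dimension $r=\dim T$, whose weights add up to $r+|R_+|<\dim\gg$.
\item[(iii)] The fixed components of $\wt Z$ are the nonempty $\wt F=X_1\git T$, where $\lambda$ is a cocharacter and $X_1$ is a component of $X'_\lambda$. Those of $Z$ are the nonempty $F=X_1\git G_\lambda$, with $(\lambda,X_1)$ taken modulo $W$. The pair $(X_1,G_\lambda)$ satisfies Assumption \ref{ass}.
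\item[(iv)] For $\lambda=0$ we get $Y$ and $\wt Y$, with normal bundle associated with $\gg$, of weight $1$. For all other components, $G_\lambda\neq G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $h\in T$ fix a $T$-semistable point $(x,\xi)$, and let $C$ be the connected centralizer of $h$ in $G$. Some $T$-invariant section not vanishing at $(x,\xi)$ is the product of a weight vector $f\in H^0(X,\cL^n)$, $n>0$, and a monomial in the weight coordinates of $\gg$. Since $h$ fixes $\xi$, only roots of $C$ occur in this monomial. So the weight of $f$ lies in the root lattice of $C$, and the product of the translates of $f$ under the Weyl group of $C$ is $T$-invariant. The component of $X^h$ through $x$ is irreducible and stable under $C$, so this product does not vanish identically on it. Hence $h$ fixes a point of $X^\sst(T)$, and $h=1$. The action of $\CC^*$ is contracting because $H^0(X,\cO)^T=\CC$.

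(ii) As $G\cdot(X\times\gt)$ is dense in $X'$, a $G$-invariant function on $X'$ is determined by its restriction to $X\times\gt$. This restriction lies in $\CC[\gt]^W=\CC[\gg]^G$. So $Z$ is projective over $\gg\git G$. The weights are the degrees of $W$, whose sum is $r+|R_+|$, while $\dim\gg=r+2|R_+|$.

(iii) The actions are free, so a fixed point of either quotient determines a cocharacter, up to conjugation in the case of $G$. It remains to see that a $G$-unstable point of $X'_\lambda$ is $G_\lambda$-unstable. Its optimal destabilizing parabolic subgroup \cite{Kem} is normalized by $\lambda$, because $\lambda$ acts on the point as the scaling does. So this subgroup contains $\lambda$. A maximal torus of it containing $\lambda$ also contains an optimal cocharacter, which then lies in $G_\lambda$.

For Assumption \ref{ass}, note that $H^0(X_1,\cO)^T$ is finite over $H^0(X',\cO)^T$ and is $\CC^*$-invariant. It is thus finite dimensional, hence equal to $\CC$.

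(iv) If $\lambda$ is central, then $X'_\lambda=X^\lambda\times\{0\}$. This has no semistable point unless $\lambda=0$.
\end{proof}

We keep the notation $F,\wt F$ of (iii), allowing $F$ to be empty. We write $\Phi_F$ and $\sigma_F$ for the isometry and the mirror map of $(X_1,G_\lambda)$. In equivariant $K$-theory,
\begin{equation}\label{eq:normal}
N_F=N_{X_1/X'}-\gg/\gg_\lambda,\qquad N_{\wt F}=N_{X_1/X'}.
\end{equation}
So the Chern roots of $N_{\wt F}$ are those of $N_F$ together with the pairs $\pm\alpha$, for $\alpha\in R_+$ with $\langle\alpha,\lambda\rangle\neq0$. Such a pair contributes $\pm\sqrt{-1}/\alpha$ to $\Gamma_{\wt F}$, and $(-1)^{\alpha\cdot d}$ to the weight of $\wt F$. We give $Z$ and $\wt Z$ the weights \eqref{eq:weight}. The weights of $F$ and $\wt F$ are then related as in \eqref{eq:weight}, for the group $G_\lambda$. Those of $Y$ and $\wt Y$ are the original ones, because $\det\gg$ is trivial.

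Kirwan surjectivity holds $\CC^*$-equivariantly for $Z$ and $\wt Z$, by the same stratification. Martin's formula on the fixed components, together with \eqref{eq:normal}, gives Martin's formula for $Z$. As in \S\ref{subsec:setting} we obtain a $k[m]$-linear isometry $\Phi$ from $H_Z$ onto $H_{\wt Z}^a$, with $\Phi(1)=\omega$. By the preceding computation,
\begin{equation}\label{eq:Gamma}
\Gamma_{\wt F}\,i_{\wt F}^*\Phi=c_F\,\Phi_F\,\Gamma_F\,i_F^*,\qquad c_F^2=|W_\lambda|/|W|.
\end{equation}

Let $\tau=\sum\tau^i\phi_i$, where $(\phi_i)$ is a $k[m]$-basis of the even part of $H_{\wt Z}^W$. We choose this basis so that some of the $\phi_i$ restrict to a basis of the even part of $H^*(\wt Y)^W$, and the others restrict to zero. Then $i_{\wt Y}^*\tau$ does not involve $m$. Set
\[
M^a=\Phi^{-1}M_{\wt Z}(\tau)\Phi,\qquad M^a1=1+\theta/z+O(z^{-2}),\qquad U=M_Z(\theta)^{-1}M^a,
\]
where the second formula defines $\theta$. The operator $U$ is symplectic, and its expansion in $z^{-1}$ preserves $H_Z$. It satisfies $U\equiv\id\bmod Q$, $U=\id+O(z^{-1})$ and $U1=1+O(z^{-2})$.

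We apply Proposition \ref{prop:loc} to $(Z,\theta)$ and to $(\wt Z,\tau)$. Denote the results by $s_F,\Psi_F$ and by $t_F,\wt\Psi_{\wt F}$. By uniqueness, $t_F$ is $W_\lambda$-invariant. Set $M_F^a(t)=\Phi_F^{-1}M_{\wt F}(t)\Phi_F$. By \eqref{eq:Gamma} there is a power series $\Psi^\circ=(\Psi^\circ_F)$ in $z$, equal to $\Psi$ modulo $Q$, such that
\begin{equation}\label{eq:factor}
\wt\Psi_{\wt F}\Phi=c_F\Phi_F\Psi_F^\circ,\qquad U=\Psi^{-1}\Big(\bigoplus_FM_F(s_F)^{-1}M_F^a(t_F)\Big)\Psi^\circ.
\end{equation}

\subsection{Genus zero}

\begin{lemma}\label{lem:poles}
The coefficients of $U$, as rational functions of $z$ over $k(m)$, have no pole outside $z=0$.
\end{lemma}

\begin{proof}
We show that there is no pole along $m=cz$ for rational $c>0$. The case $c<0$ follows, because $U(-z)$ is the adjoint of $U(z)^{-1}$ and $U\equiv\id\bmod Q$.

Let $B\supset T$ be a Borel subgroup, and let $\pi:\Fl=X'^{\,\sst}(G)/B\to Z$ be the flag bundle. We choose $B$ so that the vertical tangent bundle has Chern roots $R_+$. An $S^1$-invariant reduction of $X'^{\,\sst}(G)\to Z$ to a maximal compact subgroup gives an $S^1$-equivariant map $j:\Fl\to\wt Z$. On anti-invariant classes, $\Phi^{-1}$ is a constant multiple of $\pi_*j^*$. For $a,a'\in H_Z$, set $f=M_Z(\theta)a'$ and $\wt f=M_{\wt Z}(\tau)\Phi a$. Then $(a',Ua)$ is a constant multiple of
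\[
J(m,z)=\int_{\Fl}\pi^*f(m,-z)\cdot j^*\wt f(m,z).
\]

Let $F'$ be a fixed component of $\Fl$, mapping to $F$ and to $\wt F$. The Chern roots of its normal bundle are those of $N_F$ and the $\alpha\in R_+$ whose $\CC^*$-weight $w_\alpha$ on $\wt F$ is nonzero. Set $\delta(h)=1$ if $h\in\ZZ$, and $\delta(h)=0$ otherwise. Direct inspection gives
\begin{align*}
\Delta(u,h,z)\,\Delta(u,-h,-z)&=\frac{u^{\delta(h)}}{u+hz},\\
\Delta(u,h,z)\,\Delta(-u,-h,z)&=(-1)^{\lfloor h\rfloor}\frac{u^{\delta(h)}}{u+hz}.
\end{align*}
Use the first identity for the roots of $N_F$, and the second for the pairs $\pm\alpha$. With $\mu$ as in Lemma \ref{lem:shift}, we find on $F'$
\[
\frac{(\cS_{-c}f)(m,-z)\cdot(\cS_c\wt f)(m,z)}{\eu(N_{F'/\Fl^\mu})(m)}=\zeta\,\frac{f(m+cz,-z)\cdot\wt f(m+cz,z)}{\eu(N_{F'/\Fl})(m+cz)}.
\]
Here the powers of $Q$ and of the $x_j$ have cancelled. The sign $(-1)^{2\rho\cdot d}$ in the weight of $\wt Z$ contributes $\prod_\alpha e^{\pi icw_\alpha}$, so that
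\[
\zeta=\prod_{\alpha\in R_+}e^{\pi i(cw_\alpha-\lfloor cw_\alpha\rfloor)}.
\]
This number depends only on the characters by which $\mu$ acts on the root line bundles. It is therefore constant on each component of $\Fl^\mu$.

Summing over $F'$ gives
\[
J(m+cz,z)=\int_{\Fl^\mu}\zeta^{-1}\,\pi^*(\cS_{-c}f)(m,-z)\cdot j^*(\cS_c\wt f)(m,z).
\]
By Lemma \ref{lem:shift}(i) and the properness of $\pi$, the integrand has compact support, and the integral lies in $k[m](\!(z^{-1})\!)$. A rational function with such an expansion, whose denominator is a product of linear forms, has no pole along $m=0$. So $J$ has no pole along $m=cz$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(a)]
Set $D(t)=M_Y(\sigma_Y(t))^{-1}M_Y^a(t)$. Like $U$, it satisfies $D\equiv\id\bmod Q$, $D=\id+O(z^{-1})$ and $D1=1+O(z^{-2})$. We show that $U=\id$ and $D=\id$, order by order in $Q$. Assume that $U\equiv\id+Q^nU_n$ and $D\equiv\id+Q^nD_n$ modulo $Q^{n+1}$, with $n\geq1$.

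For $F\neq Y$ we have $M_F^a(t_F)=M_F(\sigma_F(t_F))$, by the induction on $G$. The middle factor of $U$ in \eqref{eq:factor} is $\id+O(z^{-1})$. Modulo $Q^n$ it equals $\Psi(\Psi^\circ)^{-1}$, which is regular at $z=0$, so it is the identity modulo $Q^n$. Hence $\sigma_F(t_F)\equiv s_F+Q^n\beta_F\bmod Q^{n+1}$ for some classes $\beta_F$, and this holds for $F=Y$ as well.

By Lemma \ref{lem:poles}, $U_n$ is equal to its polar part $[U_n]_-$ at $z=0$. Set $t=i_{\wt Y}^*\tau$. Taking polar parts in \eqref{eq:factor}, we obtain
\begin{align*}
i_F^*U_n&=z^{-1}\beta_F\,i_F^*\qquad(F\neq Y),\\
i_Y^*U_n&=\Big(z^{-1}\beta_Y+\big[(\Gamma_Y^+)^{-1}D_n(t+\gamma_{\wt Y})\,\Gamma_Y^+\big]_-\Big)i_Y^*.
\end{align*}
Write $O(m^{-1})$ for series whose coefficients are polynomials in $m^{-1}$ without constant term. We have $\gamma_{\wt Y}=O(m^{-1})$ and $\Gamma_Y^+=m^{-\dim\gg/2}(1+O(m^{-1}))$. So the bracket is $D_n(t)+O(m^{-1})$. Since $U_n1$ and $D_n1$ are $O(z^{-2})$, it follows that $\beta_F=0$ for $F\neq Y$, and that $\beta_Y=O(m^{-1})$.

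Let $a,b\in H_Z$ lift classes $a_0,b_0\in H^*(Y)$ that do not involve $m$. The class $U_na$ vanishes on all fixed components other than $Y$, and
\[
i_Y^*U_na=D_n(t)a_0+O(m^{-1}).
\]
By Lemma \ref{lem:Z}(ii), the coefficients of
\[
m^r\int_Zb\cdot U_na=m^r\int_Y\frac{b_0\cdot i_Y^*U_na}{\eu(N_Y)}
\]
are polynomials in $m$. The right-hand side has degree at most $r-\dim\gg<0$ in $m$, so it vanishes. As $a_0$ and $b_0$ are arbitrary, $i_Y^*U_n=0$. Hence $U_n=0$ and $D_n=0$.
\end{proof}

Since $U=\id$, formula \eqref{eq:factor} now gives, for all $F$,
\begin{equation}\label{eq:final}
s_F=\sigma_F(t_F),\qquad\wt\Psi_{\wt F}\,\Phi=c_F\,\Phi_F\,\Psi_F.
\end{equation}

\subsection{All genera}

\begin{proof}[Proof of Theorem \ref{th:main}(b)]
We apply Definition \ref{def:matched} to $\Phi$, $\Omega^Z_\theta$ and $\Omega^{\wt Z}_\tau$, which are defined over $\Frac\cB$. We also apply it to $\Phi_F$, $\Omega^F_{\sigma_F(t_F)}$ and $\Omega^{\wt F}_{t_F}$, with the group $W_\lambda$. We work over an algebraic closure of $\Frac\cB'$.

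By Proposition \ref{prop:loc}, we obtain splittings of $\Omega^Z_\theta$ and $\Omega^{\wt Z}_\tau$ by composing $\Psi$ and $\wt\Psi$ with splittings of the theories of the fixed components. The resulting bijection of branches for $\wt Z$ is $W$-equivariant, and the stabilizer of $\wt F$ in $W$ is $W_\lambda$. By \eqref{eq:final}, the blocks of $\Phi$ with values in $\wt F$ are $c_F$ times those of $\Phi_F$, and $|W|^{1/2}c_F=\pm|W_\lambda|^{1/2}$. Consequently, a branch of $Z$ belonging to $F$ is matched if and only if the corresponding branch of $F$ is matched.

The point $t_F$ is generic. Indeed, modulo $Q$ it equals $i_{\wt F}^*\tau+\gamma_{\wt F}$. Over $k'$, the map $\tau\mapsto i_{\wt F}^*\tau$ is onto the even part of $H^*(\wt F)^{W_\lambda}$, by localization. So the substitution $t\mapsto t_F$ embeds the ring $\cA$ of $(X_1,G_\lambda)$, taken over $k'$, into $\cB'$.

For $F\neq Y$, the induction hypothesis and Lemma \ref{lem:criterion} therefore show that all branches of $F$ are matched. So every branch of $Z$ not belonging to $Y$ is matched.

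The assumptions of Proposition \ref{prop:conj} hold, by Lemma \ref{lem:Z}(ii) and (iv), and because $\theta\equiv\Phi^{-1}(\omega\tau)\bmod Q$. So every branch of $Z$ is conjugate over $\Frac\cB$ to a matched branch, and is itself matched. In particular this applies to the branches belonging to $Y$. Hence all branches of $\Omega^Y_{\sigma_Y(t_Y)}$ are matched. As $t_Y$ is generic and being matched is unaffected by field extensions, the same holds for $\Omega^Y_{\sigma_Y(t)}$ over an algebraic closure of $\Frac\cA$. Lemma \ref{lem:criterion} concludes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGV} D.~Abramovich, T.~Graber and A.~Vistoli, \emph{Gromov-Witten theory of Deligne-Mumford stacks}, Amer. J. Math. \textbf{130} (2008).
\bibitem{Beh} K.~Behrend, \emph{The product formula for Gromov-Witten invariants}, J. Algebraic Geom. \textbf{8} (1999).
\bibitem{BD} A.~Beilinson and V.~Drinfeld, \emph{Chiral algebras}, Amer. Math. Soc., 2004.
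\bibitem{BCK1} A.~Bertram, I.~Ciocan-Fontanine and B.~Kim, \emph{Two proofs of a conjecture of Hori and Vafa}, Duke Math. J. \textbf{126} (2005).
\bibitem{BCK2} A.~Bertram, I.~Ciocan-Fontanine and B.~Kim, \emph{Gromov-Witten invariants for abelian and nonabelian quotients}, J. Algebraic Geom. \textbf{17} (2008).
\bibitem{CKS} I.~Ciocan-Fontanine, B.~Kim and C.~Sabbah, \emph{The abelian/nonabelian correspondence and Frobenius manifolds}, Invent. Math. \textbf{171} (2008).
\bibitem{CK} I.~Ciocan-Fontanine and Y.~Koto, \emph{A mirror theorem for partial flag bundles}, arXiv:2602.09602.
\bibitem{CG} T.~Coates and A.~Givental, \emph{Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. \textbf{165} (2007).
\bibitem{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, \emph{Virasoro constraints for toric bundles}, arXiv:1508.06282.
\bibitem{CLS} T.~Coates, W.~Lutz and Q.~Shafi, \emph{The abelian/non-abelian correspondence and Gromov-Witten invariants of blow-ups}, arXiv:2108.10922.
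\bibitem{Del} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).
\bibitem{FL} H.~Fan and Y.-P.~Lee, \emph{On Gromov-Witten theory of projective bundles}, Michigan Math. J. \textbf{69} (2020).
\bibitem{Giv1} A.~Givental, \emph{Gromov-Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. \textbf{1} (2001).
\bibitem{Giv2} A.~Givental, \emph{Symplectic geometry of Frobenius structures}, in: Frobenius manifolds, Vieweg, 2004.
\bibitem{Gon} E.~Gonz\'alez, \emph{Quantum Kirwan and shift operators}, arXiv:2612.20245.
\bibitem{GW} E.~Gonz\'alez and C.~Woodward, \emph{Quantum Witten localization and abelianization for qde solutions}, arXiv:0811.3358.
\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).
\bibitem{GV} T.~Graber and R.~Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. \textbf{130} (2005).
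\bibitem{Ir1} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. \textbf{21} (2017).
\bibitem{Ir2} H.~Iritani, \emph{Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.
\bibitem{IK} H.~Iritani and Y.~Koto, \emph{Quantum cohomology of projective bundles}, arXiv:2307.03696.
\bibitem{Jan} F.~Janda, \emph{Relations on $\overline M_{g,n}$ via equivariant Gromov-Witten theory of $\PP^1$}, arXiv:1509.08421.
\bibitem{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).
\bibitem{KS} B.~Kim and C.~Sabbah, \emph{Quantum cohomology of the Grassmannian and alternate Thom-Sebastiani}, Compos. Math. \textbf{144} (2008).
\bibitem{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton Univ. Press, 1984.
\bibitem{KM} M.~Kontsevich and Yu.~Manin, \emph{Relations between the correlators of the topological sigma-model coupled to gravity}, Comm. Math. Phys. \textbf{196} (1998).
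\bibitem{Mar} S.~Martin, \emph{Symplectic quotients by a nonabelian group and by its maximal torus}, arXiv:math/0001002.
\bibitem{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, \emph{Relations on $\overline M_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015).
\bibitem{Tel} C.~Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. \textbf{188} (2012).
\bibitem{Webb} R.~Webb, \emph{The abelian-nonabelian correspondence for $I$-functions}, arXiv:1804.07786.
\end{thebibliography}

\end{document}
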